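# Ribbon concordance and simplicial volume beyond fibered knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gordon asked in 1981 whether simplicial volume is monotone under ribbon concordance. Agol and Ren proved this when both knots are fibered. We prove it, with no hypothesis on the larger knot, whenever the smaller knot has a free Seifert surface with nonsingular Seifert matrix. This covers all alternating, positive, homogeneous and fibered knots. We also prove it for arbitrary knots when the concordance has one band, and we show that simplicial volume is superadditive under band sum.

## 1. Introduction

Write $X_K$ for the exterior of a knot $K$, and $\|K\|$ for the simplicial volume of $(X_K,\partial X_K)$. Let $v_3$ be the volume of the regular ideal tetrahedron. For $K\subset S^3$, the number $v_3\|K\|$ is the total volume of the hyperbolic JSJ pieces of $X_K$ [Gr, So, Th]. Write $J\le K$ if there is a ribbon concordance from $J$ to $K$.

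**Question** (Gordon [Go, Question 6.4]). Does $J\le K$ imply $\|J\|\le\|K\|$?

The best previous results require $J$ to be fibered.

- Agol and Ren [AR, Theorem 1.4] answer the question affirmatively when $K$ is fibered. In that case $J$ is fibered too.
- For fibered $J$ and arbitrary $K$, Baldwin, Hanselman and Sivek [BHS, Theorem 1.6], extending [BS], prove $\|J\|\le \frac{3\pi}{v_3}(2g-1)\log(\delta!)$. Here $g$ and $\delta$ are the genus and arc index of $K$.

Let $J\subset S^3$, and let $K$ be a knot in a homology sphere. A *ribbon homology cobordism* from $X_J$ to $X_K$ is a 4-manifold $W$ with $H_*(W,X_J;\mathbb Z)=0$, obtained from $X_J\times I$ by attaching $n$ one-handles and $n$ two-handles to the interior of $X_J\times\{1\}$, turning it into $X_K$. The exterior of a ribbon concordance is an example. So is the exterior of a ribbon $\mathbb Z$-homology concordance in the sense of Guth [Gu].

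Call a Seifert surface *admissible* if its complement is a handlebody and its Seifert matrix has nonzero determinant.

**Theorem A.** *Let $W$ be a ribbon homology cobordism from $X_J$ to $X_K$. Then $\|J\|\le\|K\|$ in each of the following cases:*

1. *$J$ has an admissible Seifert surface;*
2. *$n=1$.*

A fiber surface is admissible. So is the surface that Seifert's algorithm produces from a homogeneous diagram: its complement is a handlebody, and the Conway polynomial has degree twice its genus [Cr]. Alternating and positive diagrams are homogeneous.

**Corollary B.** *If $J$ is alternating, positive, homogeneous or fibered, then $\|J\|\le\|K\|$ for every knot $K\ge J$.*

The next result is the volume analogue of the theorem of Gabai and Scharlemann that genus is superadditive under band sum.

**Corollary C.** *If $K$ is any band sum of the components of a split link $K_1\sqcup K_2$, then $\|K\|\ge\|K_1\|+\|K_2\|$.*

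**Corollary D.** *A sequence $K_1\ge K_2\ge\cdots$ of distinct knots contains only finitely many hyperbolic knots with admissible Seifert surfaces.*

We do not settle Gordon's question in full. It remains open when $J$ has no admissible surface and the concordance has several bands.

### Method

Guth [Gu], following Daemi, Lidman, Vela-Vick and Wong [DLVW], shows that a ribbon homology concordance induces a split injection on link Floer homology. The key point is that the attaching circles $\gamma_j$ of the two-handles and the cores $\eta_j$ of the one-handles satisfy
$$\gamma_1\wedge\dots\wedge\gamma_n=\pm\,\eta_1\wedge\dots\wedge\eta_n$$
modulo classes from the incoming end. A construction that sees only this product cannot tell $W$ from a product cobordism.

Our argument resembles this in one respect. The ratio of the two products controls the Jacobian of the equations for extending a flat $\mathrm{PSL}_2(\mathbb C)$-connection across $W$, and it stays nonzero in $p$-group covers. So generic connections extend wherever the connections on the incoming end form an irreducible variety (§4). A sutured hierarchy provides $p$-covers with this property, once a negligible fraction of the 2-cells is deleted (§5). Averaging then extends the volume class across $W$ without increasing its norm (§6).

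The use of bounded cohomology and averaging follows [AR]. Extending representations across $W$ goes back to Gordon's use of [GR]. Transferring bounded classes along cocycles is standard; see [MS]. The marked complexes of §5 resemble the bislim structures of [HW].

Throughout, $H=\pi_1X_J$ and $G=\pi_1W$.

## 2. Bounded classes

Bounded cohomology has real coefficients, and bounded cocycles on groups are homogeneous.

If every component of a subcomplex $A\subset X$ has amenable fundamental group, then $H^3_b(X,A)\to H^3_b(X)=H^3_b(\pi_1X)$ is an isometric isomorphism [Gr, B+]. So if $X$ is a compact oriented 3-manifold with toral boundary, each $\beta\in H^3_b(\pi_1X)$ has a value $\beta[X]$ on the relative fundamental class. By the same isomorphism, these values add when $X$ is cut along tori. By duality, $\|X\|=\sup\{\beta[X]:\|\beta\|\le1\}$.

The fundamental classes of $X_J$ and $X_K$ agree in $H_3(W,\partial X_J\times I)$. Hence
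$$\beta|_H[X_J]\le\|\beta\|\cdot\|K\|\qquad\text{for all }\beta\in H^3_b(G).\tag{1}$$

Let a group $\Phi$ act on the right on a probability space $\Omega$, preserving the measure. A *cocycle* with values in a group $L$ is a measurable map $f:\Phi\times\Omega\to L$ with $f(gg',\omega)=f(g,\omega)f(g',\omega g)$. Below, either $\Omega$ is finite or $L$ is countable. If $c$ is a bounded $d$-cocycle on $L$, then
$$c_f(g_0,\dots,g_d)=\int_\Omega c\big(f(g_0,\omega),\dots,f(g_d,\omega)\big)\,d\omega$$
is a bounded cocycle on $\Phi$ of norm at most $\|c\|_\infty$.

Given a sequence $(\Omega_i,f_i)$, call $r\in\Phi$ *negligible* if the measure of
$$\{\omega\in\Omega_i:\ \omega r=\omega,\ f_i(r,\omega)=1\}$$
tends to $1$. The negligible elements form a normal subgroup. Fix a nonprincipal ultrafilter on $\mathbb N$.

**Lemma 2.1.** *If $R\lhd\Phi$ is normally generated by negligible elements, the pointwise ultralimit of the $c_{f_i}$ descends to a cocycle on $\Phi/R$ of norm at most $\|c\|_\infty$.*

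*Proof.* Invariance, the cocycle identity and the bound pass to the limit. For $r\in R$ we have $f_i(gr,\omega)=f_i(g,\omega)f_i(r,\omega g)$. This equals $f_i(g,\omega)$ off a set whose measure tends to $0$. ∎

## 3. One pair of handles

A group is *locally indicable* if every nontrivial finitely generated subgroup maps onto $\mathbb Z$. Knot groups are locally indicable [HS]. We use the following results of Howie [Ho, Corollary 3.4 and Theorem 4.2].

> Let $A,B$ be locally indicable. Let $r\in A*B$ be cyclically reduced, of length at least $2$, and not a proper power. Then $(A*B)/\langle\!\langle r\rangle\!\rangle$ is locally indicable, and no nonempty proper subword of $r$ is trivial in it.

For a subset $T$ of a group acting on $\Omega$, a *$T$-path* is a finite sequence $\omega,\ \omega t_1,\ \omega t_1t_2,\dots$ with all $t_k\in T$.

**Lemma 3.1.** *Let $\Gamma$ be countable and locally indicable, and let $D\subset\Gamma$ be finite and nonempty. There is $g\in D$ such that $T=g^{-1}D\smallsetminus\{1\}$ has the following property. For every $\varepsilon>0$ there are a measure-preserving action of $\Gamma$ on a probability space $\Omega$, and a set $E\subset\Omega$ of measure at most $\varepsilon$, such that the $T$-paths avoiding $E$ have bounded length.*

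*Proof.* We use induction on $|D|$. If $|D|=1$, then $T$ is empty and we take $E=\emptyset$.

Otherwise fix $d_0\in D$, let $Q=\langle d_0^{-1}D\rangle$, and choose a surjection $\varphi:Q\to\mathbb Z$. Let $D_0\subsetneq D$ be the set on which $\varphi(d_0^{-1}d)$ is smallest. Induction gives $g\in D_0$, the set $T_0=g^{-1}D_0\smallsetminus\{1\}$, and a pair $(\Omega_0,E_0)$ for $\varepsilon/2$. We have $\varphi=0$ on $T_0$, and $1\le\varphi\le b$ on $T\smallsetminus T_0$ for some integer $b$.

Take an integer $N>\max(b,2b/\varepsilon)$ and put
$$\Omega_1=\{u:\Gamma\to\mathbb Z/N \mid u(aq)=u(a)+\varphi(q)\text{ for }a\in\Gamma,\ q\in Q\}.$$
Let $\Gamma$ act by $(u\gamma)(a)=u(\gamma a)$. The space $\Omega_1$ is a coset of the compact group $(\mathbb Z/N)^{\Gamma/Q}$, and the action preserves Haar measure. The set $E_1=\{u:u(1)\in\{0,\dots,b-1\}\}$ has measure $b/N$.

Since $(ut)(1)=u(1)+\varphi(t)$, a $T$-path avoiding $E_1$ has fewer than $N$ steps outside $T_0$. A $T$-path avoiding $E_0$ has boundedly many consecutive steps in $T_0$. So we may take $\Omega=\Omega_0\times\Omega_1$ and $E=(E_0\times\Omega_1)\cup(\Omega_0\times E_1)$. ∎

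**Proposition 3.2.** *If $n=1$, every bounded cocycle $c$ on $H$, of any degree, is the restriction of a bounded cocycle on $G$ of the same norm.*

*Proof.* We have $G=(H*\langle x\rangle)/\langle\!\langle r\rangle\!\rangle$, where $x$ has exponent sum $\pm1$ in $r$. So $r$ is not a proper power. After cyclic reduction,
$$r=a_1x^{e_1}\cdots a_mx^{e_m},\qquad e_j=\pm1,\quad a_j\in H,$$
with $a_j\ne1$ whenever $e_{j-1}=-e_j$, indices being cyclic. Substituting $xh$ for $x$, with $h\in H$ outside a finite set, we may assume that every $a_j\neq1$. Howie's results now apply.

Let $g_j\in G$ be the image of the prefix ending in $a_j$ if $e_j=1$, and of the prefix ending in $a_jx^{-1}$ if $e_j=-1$. The $g_j$ are distinct and $G$ is locally indicable. Apply Lemma 3.1 to $D=\{g_1,\dots,g_m\}$, obtaining $g$, $T$, $\Omega$ and $E$.

Any measurable $\xi:\Omega\to H$ defines an $H$-valued cocycle for $H*\langle x\rangle$ by $f(h,\omega)=h$ for $h\in H$ and $f(x,\omega)=\xi(\omega)$. It satisfies
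$$f(r,\omega g^{-1})=\prod_{j=1}^m a_j\,\xi(\omega g^{-1}g_j)^{e_j}.$$
Exactly one $g_j$ equals $g$. So the equation $f(r,\omega g^{-1})=1$ expresses $\xi(\omega)$ in terms of the values $\xi(\omega t)$ with $t\in T$.

Set $\xi=1$ on $E$. Define $\xi$ off $E$ by this equation, recursively on the length of the longest $T$-path from $\omega$ that avoids $E$. Then $\xi$ is measurable, and $f(r,\cdot)=1$ off a set of measure at most $\varepsilon$.

Let $\varepsilon\to0$. The element $r$ acts trivially on each $\Omega$, so it is negligible. Each $c_f$ restricts to $c$ on $H$. Now apply Lemma 2.1. ∎

Proposition 3.2, inequality (1) and duality prove **Theorem A(2)**.

*Proof of Corollary C.* Perform $0$-surgery on a small circle around the band. The resulting $S^1\times S^2$ contains a nonseparating sphere meeting $K$ twice. Cutting along this sphere and capping off with trivial ball–arc pairs gives $(S^3,K_1\sqcup K_2)$, with one ball on each component. Since this link is split, the surgered exterior is $X_{K_1\#K_2}\#(S^1\times S^2)$.

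The dual surgery curve generates $H_1(S^1\times S^2)$. So one one-handle, followed by one two-handle along this curve, gives a ribbon homology cobordism from $X_{K_1\#K_2}$ to $X_K$. Apply Theorem A(2) and the equality $\|K_1\#K_2\|=\|K_1\|+\|K_2\|$ [So]. ∎

## 4. Extending flat labellings

A *complex* is a finite 2-complex whose faces are polygons, with each side glued to an edge. For a group $L$, an *$L$-labelling* assigns an element of $L$ to each oriented edge, with inverse elements on opposite orientations. It is *flat* at a face if the product around that face is $1$.

Let $P$ be a finite group and $\Omega$ a finite nonempty right $P$-set. A $P$-labelling of a complex $Z$ defines a cover of its 1-skeleton with fiber $\Omega$. The boundary of each face has $|\Omega|$ lifts. A *partial cover* is obtained by attaching faces along some of the closed lifts. Its *defect* is the total number of lifts along which no face is attached, divided by $|\Omega|$.

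If $P$ is a $p$-group, we speak of a *partial $p$-cover*. A partial $p$-cover of a partial $p$-cover of $Z$ is a partial $p$-cover of $Z$, because a wreath product of $p$-groups is a $p$-group.

**Lemma 4.1.** *Let $Z_0\subset Z$ be complexes with $H_2(Z,Z_0;\mathbb F_p)=0$, and let $P$ be a finite $p$-group.*

*(a) Every $P$-labelling of $Z_0$, flat or not, extends to a labelling of $Z$ that is flat at all faces outside $Z_0$.*

*(b) Let $Z_0'$ be a partial cover of $Z_0$ defined by this labelling. Form $Z'$ by adding all lifts of the cells outside $Z_0$. Then $H_2(Z',Z_0';\mathbb Q)=0$.*

*Proof.* (a) We use induction on $|P|$. Choose a central subgroup $\mathbb Z/p$, solve the problem in the quotient, and lift the new labels arbitrarily to $P$. The products around the new faces form an element of $C^2(Z,Z_0;\mathbb F_p)$. By hypothesis the relative coboundary $C^1\to C^2$ is onto. So we can correct the new labels by central elements.

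(b) The $P$-module $\mathbb F_p[\Omega]$ has a filtration with trivial one-dimensional quotients. This filters the map $C_2(Z',Z_0';\mathbb F_p)\to C_1(Z',Z_0';\mathbb F_p)$. Each graded piece is the corresponding map for $(Z,Z_0)$, which is injective. So the map is injective modulo $p$, and hence over $\mathbb Q$. ∎

Call a complex *triangular* if its faces can be ordered so that each face has an edge, its *pivot*, that occurs exactly once in that face and in no earlier face. This property survives deleting faces and passing to partial covers.

A triangular complex collapses to a graph. A flat labelling of it is determined by arbitrary labels on the non-pivot edges, since the pivots can be solved for in order.

**Lemma 4.2.** *Let $L=\mathrm{PSL}_2(\mathbb C)$. Suppose that $Z_0\subset Z$, that $Z_0$ is triangular, and that $H_2(Z,Z_0;\mathbb Q)=0$. Then the flat $L$-labellings of $Z_0$ that extend to flat labellings of $Z$ are dense, in the classical topology, among all flat $L$-labellings of $Z_0$.*

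*Proof.* The flat labellings of $Z_0$ form an irreducible variety $L^d$, which contains the trivial labelling. Suppose there are $k$ new edges and $l$ new faces. The products around the new faces define a morphism $F:L^d\times L^k\to L^l$.

At the trivial labelling, the derivative of $F$ in the second variable is the coboundary
$$C^1(Z,Z_0;\mathfrak{sl}_2)\to C^2(Z,Z_0;\mathfrak{sl}_2),$$
which is onto. By the implicit function theorem, the projection of $F^{-1}(1)$ to $L^d$ contains a nonempty classical open set. By Chevalley's theorem this projection is constructible. It therefore contains a nonempty Zariski open subset of $L^d$, and such a subset is classically dense. ∎

## 5. Triangular covers of knot exteriors

This section proves the following statement. It is the only place where admissibility is used.

**Theorem 5.1.** *Let $J$ be a nontrivial knot with an admissible Seifert surface, and let $p$ be a prime not dividing the determinant of its Seifert matrix. There is a connected complex $Z$ with $\pi_1Z=H$ that has triangular partial $p$-covers of arbitrarily small defect.*

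### 5.1 Marked complexes

A complex is *marked* if each face has two distinct sides, called its *top* and *bottom*, and no edge carries two tops or two bottoms.

Suppose that distinct sides $a$ of $c$ and $a'$ of $c'$ are glued to the same edge, and that $a$ is a top or $a'$ is a bottom. Then we draw an *arrow* $c\to c'$. We allow $c=c'$. Markings lift to partial covers, and arrows upstairs project to arrows.

A marked complex is *layered* if its arrows form no directed cycle. Order its faces so that arrows increase. Then the top edge of a face occurs once in that face and in no earlier face. Likewise its bottom edge occurs once in it and in no later face. In particular, layered complexes are triangular.

A map $Y'\to Y$ of marked complexes is a *step* if the following conditions hold.

- It is injective on edges, injective on faces, and $\pi_1$-injective on each component.
- There are an integral 1-cocycle $\varphi$ on $Y$ and a real *height* function on the faces of the associated $\mathbb Z$-cover. The deck generator raises heights by $1$. Every arrow either raises height, or preserves height and joins two lifts of faces of $Y'$.

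We allow $\varphi=0$, in which case the cover is $Y\times\mathbb Z$. Call $Y$ *hierarchical* if there is a chain of steps $Y_m\to\dots\to Y_0=Y$ in which $Y_m$ has no faces.

### 5.2 Models for sutured manifolds

Let $M$ be a balanced sutured manifold. Shrink its annuli to curves, so that $\partial M=R_-\cup_sR_+$. Let $V\subset s$ be a finite set meeting every suture, and write $\Pi(\cdot)$ for fundamental groupoids on $V$. The groupoids $\Pi(R_\pm)$ are free.

A *model* of $(M,V)$ consists of:

- a marked complex $Y$ with vertex set $V$, and an isomorphism $\Pi(Y)\cong\Pi(M)$ fixing $V$;
- a basis of $\Pi(R_-)$ indexed by the edges carrying no top;
- a basis of $\Pi(R_+)$ indexed by the edges carrying no bottom.

Each basis element must map to the class of its edge in $\Pi(M)$.

**Lemma 5.2.** *Every taut balanced sutured manifold has a hierarchical model for some $V$.*

*Proof.* We first describe two ways to modify a hierarchical model.

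*Changing $V$.* Points of $V$ can be moved along the sutures, because these lie in both $R_-$ and $R_+$. A point can be added by attaching a new edge, along a suture, from an existing point. The new edge joins both bases.

*Changing the bases.* Up to inverting elements, any two bases of a finitely generated free groupoid are related by *slides*. A slide replaces a basis element $e$ by $e'=ef$ or $e'=fe$, where $f^{\pm1}$ is another basis element. To see this, slide each component into a star together with loops at its center, apply Nielsen's theorem to the loops, and adjust the rays by loops.

To realize a slide in $\Pi(R_-)$, add an edge $e'$ and a triangle with top $e$, bottom $e'$ and third side $f$. No arrow ends at this triangle, so the inclusion of the old complex is a step with $\varphi=0$. Slides in $\Pi(R_+)$ are symmetric. Thus both bases can be prescribed arbitrarily.

We now use Gabai's hierarchies [Ga] in the form given by Juhász [Ju, Lemma 4.5 and §8]. A taut balanced sutured manifold can be reduced to a product through taut balanced sutured manifolds, by decomposing along *good* surfaces. These are surfaces without closed components such that every boundary curve meets both $R_-$ and $R_+$.

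A product has a model with no faces. So it suffices to pass from a hierarchical model $Y'$ of $M'$ to one of $M$, where $M'$ is obtained by decomposing $M$ along a good surface $F$.

The intersections $F\cap R_\pm$ consist of arcs. Let $R_\pm^c$ be $R_\pm$ cut along these arcs. Then $R'_\pm=R^c_\pm\cup F_\pm$, where $F_\pm$ are the two copies of $F$. Each point $v\in V_0=F\cap s$ has copies $v^\pm\in F_\pm$ on the sutures of $M'$.

Every suture of $M'$ contains part of $s$. So we may assume that the vertex set $V'$ of $Y'$ consists of all the $v^\pm$ and some points of $s\smallsetminus V_0$. Let $V$ be its image in $M$. Choose a basis $\Sigma$ of the fundamental groupoid of $F$ on $V_0$, with copies $\Sigma_\pm$ in $F_\pm$.

Each arc $a$ of $F\cap R_-$ has two copies $a^\pm\subset R_-^c\cap F_\pm$. All these copies are disjoint arcs with endpoints in $V'$, so they extend to a basis of $\Pi(R^c_-)$. Let $A_-$ be this basis with the arcs $a^-$ removed. By van Kampen's theorem:

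- $A_-$ gives a basis of $\Pi(R_-)$, since $R_-$ is recovered by identifying each $a^-$ with $a^+$;
- $A_-\sqcup\Sigma_-$ is a basis of $\Pi(R'_-)$, since $R'_-$ is obtained by attaching $F_-$ along the arcs $a^-$.

Symmetrically, there is a basis $A_+\sqcup\Sigma_+$ of $\Pi(R'_+)$ such that $A_+$ gives a basis of $\Pi(R_+)$. Arrange that $Y'$ uses these two bases.

Form $Y$ from $Y'$ by identifying each $v^+$ with $v^-$, and attaching for each $e\in\Sigma$ a bigon with top $e_-$ and bottom $e_+$. By van Kampen's theorem, $Y$ is a model of $(M,V)$ with bases $A_\pm$.

The map $Y'\to Y$ is injective on edges and faces. It is $\pi_1$-injective on components because $F_\pm$ is $\pi_1$-injective in $R'_\pm$, which is incompressible in $M'$.

Finally, $Y$ has a $\mathbb Z$-cover made of copies $Y'\times\{k\}$, in which $(v^+,k)=(v^-,k+1)$ and bigons join $(e_+,k)$ to $(e_-,k+1)$. Give the faces of the $k$-th copy height $k$, and these bigons height $k+\frac12$. In $Y'$, the edge $e_+$ carries no bottom and $e_-$ carries no top. Hence every arrow involving a bigon raises height. All other arrows stay in one copy. So $Y'\to Y$ is a step. ∎

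### 5.3 From finite covers to $p$-covers

We use Lück's approximation theorem [Lü] in the following form.

> Let $B$ be a matrix over $\mathbb Z\pi$. Let $\pi_i$ be a *residual chain*, that is, a nested sequence of finite-index normal subgroups with trivial intersection. Then the nullity of $B$ on $\mathbb Q[\pi/\pi_i]$, divided by $[\pi:\pi_i]$, has a limit independent of the chain.

**Lemma 5.3.** *Let $Y$ be connected and hierarchical, with free fundamental group $\pi$. For every prime $p$, it has layered partial $p$-covers of arbitrarily small defect.*

*Proof.* Let $Y_m\to\dots\to Y_0=Y$ be the chain of steps, with cocycles $\varphi_j$ on $Y_j$. Regard the edges and faces of $Y_j$ as edges and faces of $Y$. Let $b$ exceed the height change of every arrow in every step.

**Cutting.** Let $N>b$, and suppose that $\varphi_j \bmod N$ is a coboundary on some partial cover of $Y_j$. That partial cover maps to the $N$-fold cyclic cover of $Y_j$, so its faces acquire heights in $\mathbb R/N\mathbb Z$.

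Some interval of length $b$ contains the heights of at most a fraction $b/N$ of the faces. Delete those faces. The others have real heights, and every arrow between them either raises height, or preserves it and joins two lifts of faces of $Y_{j+1}$.

**Arbitrary finite covers.** The fundamental group $Q$ of a component of $Y_j$ is a finitely generated subgroup of $\pi$. By M. Hall's theorem, the kernel of $\varphi_j\bmod N$ on $Q$ is separable in $\pi$. So some finite-index normal subgroup of $\pi$ meets each of these finitely many groups $Q$ inside the corresponding kernel.

In the associated cover, each $\varphi_j\bmod N$ is a coboundary on the pullback of $Y_j$. Cut for every $j$. A surviving directed cycle would preserve each height in turn, and so would consist of faces of $Y_m$. There are none.

Letting $N\to\infty$ and intersecting subgroups, we obtain a residual chain $\pi_i$ with this property:

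$(*)$ The cover of $Y$ given by $\pi_i$ becomes layered after deleting $o([\pi:\pi_i])$ faces.

**Passing to $p$-covers.** We prove the following statement by induction on $j$.

$(A_j)$ There are partial $p$-covers $Y'$ of $Y$ of arbitrarily small defect, each with a function $h$ from its faces to a totally ordered set, such that every arrow either raises $h$, or preserves $h$ and joins two lifts of faces of $Y_j$.

Statement $(A_0)$ is trivial, and $(A_m)$ is the lemma. Fix $Y'$ and $h$ as in $(A_j)$.

For a value $a$ of $h$, let $C_a$ be the set of lifts of faces of $Y_j$ with $h=a$. Call a face outside $C_a$ *upper* if $h\ge a$ on it, and *lower* otherwise. Assign to each upper face its top edge, and to each lower face its bottom edge.

No arrow goes from an upper face to a face that is not upper. So the edge assigned to an upper face occurs only in upper faces. Similarly, the edge assigned to a lower face occurs only in lower faces. In particular, the assigned edges are distinct and do not occur in $C_a$.

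Let $B_a$ be the square matrix of incidence numbers between the faces outside $C_a$ and their assigned edges. Compute it over $\mathbb Z\pi$, using the pullback to $Y'$ of the universal cover of $Y$.

In any cover of $Y'$, restrict the lifted matrix to a layered set of faces and their assigned edges. The result is the direct sum of two triangular matrices with diagonal entries $\pm1$, so it is invertible. By $(*)$, the normalized nullity of $B_a$ therefore tends to $0$ along the chain $\pi_i$.

Free groups are residually $p$, so $\pi$ also has a residual chain of $p$-power index. By Lück's theorem, the normalized nullity tends to $0$ along this chain as well. Pull back a sufficiently deep member to $Y'$. After deleting an arbitrarily small fraction of the faces, we obtain a partial $p$-cover $Y''$ in which the remaining rows of each of the finitely many matrices $B_a$ are linearly independent.

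For each $a$, define a rational 1-cochain $\psi_a$ on $Y''$ as follows. Let it equal $\varphi_j$ on all lifts of edges occurring in $C_a$, and $0$ on the other unassigned edges. By independence of the rows, its values on the assigned edges can be chosen so that $\delta\psi_a$ vanishes on every face not lying over $C_a$. It also vanishes over $C_a$, since $\varphi_j$ is a cocycle. So $\psi_a$ is a cocycle.

Choose an integer $D>0$ making all the $D\psi_a$ integral. Take the $p$-cover of $Y''$ defined by all the cocycles $D\psi_a\bmod p^k$. Over $C_a$, the cocycle $\varphi_j$ is now a coboundary modulo $N=p^k/\gcd(D,p^k)$.

Cut over each $C_a$. This deletes at most a fraction $b/N$ of the faces, which is arbitrarily small for large $k$. Order the remaining faces lexicographically, first by $h$ and then by the new height, taken to be $0$ on faces not coming from $Y_j$. This proves $(A_{j+1})$. ∎

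### 5.4 Proof of Theorem 5.1

Let $S$ be the admissible surface, of genus $g$. Its Seifert matrix is nonsingular, so $S$ has minimal genus. The complementary sutured manifold $M$ is therefore taut. Let $Y$ be a hierarchical model of $M$. Its fundamental group is free.

The vertices of $Y$ and the edges carrying no top form a graph $\Theta\simeq R_-\cong S$. For an edge $e$ of $\Theta$ from $v$ to $v'$, let $w_e$ be an edge path in $Y$ representing the corresponding path in $R_+\cong S$.

Form $Z$ from $Y$ by adding a loop $t_v$ at each vertex, and a *connecting face* $t_v\,e\,t_{v'}^{-1}w_e^{-1}$ for each edge $e$ of $\Theta$. By van Kampen's theorem, $\pi_1Z=H$.

The faces of $Y$ correspond bijectively to the edges outside $\Theta$, so $\chi(Y)=1-2g$. Since $H_1(Y)=\mathbb Z^{2g}$, we get $H_2(Y;\mathbb F_p)=0$. On first homology, the two maps $\Theta\to Y$ given by $e\mapsto e$ and $e\mapsto w_e$ are represented by the Seifert matrix and its transpose. Both are therefore $\mathbb F_p$-homology equivalences.

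Let $N>1$ be a power of $p$. Take the $N$-fold cyclic cover of $Z$ in which each $t_v$ passes from one copy of $Y$ to the next. Call the copies $Y^1,\dots,Y^N$. Delete the connecting faces between $Y^N$ and $Y^1$, and call the result $Z_N$.

By Mayer–Vietoris, each $Y^k$ includes into the chain of $N$ copies by an $\mathbb F_p$-homology equivalence. The complex $Z_N$ is this chain with some edges added. Hence
$$H_2(Z_N,Y^k;\mathbb F_p)=0\qquad(1\le k\le N).$$

By Lemma 5.3, choose a layered partial $p$-cover $Y'$ of $Y$ of defect at most $\varepsilon$, given by a $P$-labelling and a $P$-set $\Omega$. For each $k$, put this labelling on $Y^k$. By Lemma 4.1(a), extend it to a labelling $\sigma^k$ of $Z_N$ that is flat outside $Y^k$.

Consider the $P^N$-labelling $(\sigma^1,\dots,\sigma^N)$ and the $P^N$-set $\Omega^N$. Attach all lifts of the connecting faces of $Z_N$. For a face of $Y^k$, attach the lifts whose $k$-th coordinate is a lift attached in $Y'$. These are closed, because the other $N-1$ labellings are flat at that face.

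We obtain a partial $p$-cover of $Z$ with defect at most $\varepsilon+O(1/N)$. Its part over each $Y^k$ is a covering space of $Y'$, and so is layered.

List the faces over $Y^1$ in a layered order, then the connecting faces from $Y^1$ to $Y^2$, then the faces over $Y^2$, and so on. As pivots, use the top edges of the faces over each $Y^k$, and the side $e$ of each connecting face. The connecting faces from $Y^k$ to $Y^{k+1}$ use only edges of $Y^{k+1}$ that carry no top, each exactly once. So the partial cover is triangular. ∎

## 6. Proof of Theorem A(1)

We may assume that $J$ is nontrivial. Let $L=\mathrm{PSL}_2(\mathbb C)$ and fix $o\in\mathbb H^3$. Let $c(g_0,\dots,g_3)$ be the signed volume of the geodesic simplex with vertices $g_0o,\dots,g_3o$. This is a continuous cocycle on $L$ with $\|c\|_\infty\le v_3$. If $\rho$ is the holonomy of an oriented finite-volume hyperbolic 3-manifold $X$, then $\rho^*[c]\,[X]=\operatorname{vol}(X)$ [BBI].

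**Step 1: covers.** Take $Z$ from Theorem 5.1, with triangular partial $p$-covers $Z_i$ whose defects tend to $0$. Choose a maximal tree in $Z$, and let $\Phi$ be the free group on the remaining edges.

Consider the words in $\Phi$ of length at most $i$ that are nontrivial in $H$. Each closed lift of such a word is essential in $Z_i$. The components of $Z_i$ have free, hence residually $p$, fundamental groups. After passing to a further $p$-cover, with the same defect, none of these words has a closed lift.

Let $Z_i$ be given by the $P_i$-labelling $\sigma_i$ and the $P_i$-set $\Omega_i$, which we give the uniform measure. Relabelling the fibers, assume that $\sigma_i$ is trivial on the tree.

**Step 2: labellings that carry the volume.** The wreath product $L^{\Omega_i}\rtimes P_i$ acts on $\Omega_i$ with the tautological $L$-valued cocycle $((f,\sigma),\omega)\mapsto f(\omega)$. Let $\mathcal W$ be the product of these wreath products over all $i$, modulo negligible elements. Lemma 2.1 gives a bounded cocycle $c_{\mathcal W}$ on $\mathcal W$.

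Let $\mathcal B\lhd\mathcal W$ be the image of $\prod_iL^{\Omega_i}$. Since the defects tend to $0$, the $\sigma_i$ define a homomorphism $\sigma:H\to\mathcal W$. Its image commutes with the subgroup $L\subset\mathcal B$ of constants.

The JSJ decomposition expresses $H$ as a finite tree of groups, with vertex groups $H_v$ and edge groups $\mathbb Z^2$. Let $\rho_v:H_v\to L$ be the holonomy if the piece is hyperbolic, and trivial otherwise. Define a homomorphism $\alpha_v:H_v\to\mathcal W$ by $\alpha_v(h)=\rho_v(h)\sigma(h)$. Then $\alpha_v^*c_{\mathcal W}=\rho_v^*c$.

We claim that on each edge group $A\subset H_v$, the maps $\alpha_v$ and $\sigma$ are conjugate by an element of $\mathcal B$. By Step 1, the $\sigma_i$ give asymptotically free approximate actions of $A\cong\mathbb Z^2$. By the Rokhlin lemma for such actions [ES], all but $o(|\Omega_i|)$ points can be tiled by squares whose side lengths tend to infinity. Coordinates in these squares give maps $z_i:\Omega_i\to A$ with
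$$z_i(\omega\,\sigma_i(a))=z_i(\omega)+a$$
for the two generators $a$, represented by fixed words, and for all but $o(|\Omega_i|)$ points $\omega$. Conjugation by $(\rho_v\circ z_i)_i\in\mathcal B$ proves the claim.

Working outward from a root of the JSJ tree, we can therefore conjugate the $\alpha_v$ by elements of $\mathcal B$ until they agree on all edge groups. They then define a homomorphism $\alpha:H\to\mathcal W$ that equals $\sigma$ modulo $\mathcal B$.

Put $\beta=\alpha^*[c_{\mathcal W}]\in H^3_b(H)$. Inner automorphisms act trivially on bounded cohomology, so $\beta|_{H_v}=\rho_v^*[c]$. Additivity along tori gives
$$\beta[X_J]=v_3\|J\|.\tag{2}$$

For each generator $e$ of $\Phi$, represent $\alpha(e)$ by a sequence $(f_i(e,\cdot),\sigma_i(e))$. Give the lifts of tree edges the trivial label. Then $f_i$ is an $L$-labelling of $Z_i$, or equivalently a cocycle $\Phi\times\Omega_i\to L$. The ultralimit of the $c_{f_i}$ represents $\beta$.

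The relators of $Z$ are negligible, so $f_i$ is flat at all but $o(|\Omega_i|)$ faces. Delete those faces. Now $f_i$ is flat, $Z_i$ is still triangular, and the defects still tend to $0$.

**Step 3: crossing the cobordism.** Attach $n$ loops and $n$ faces to $Z$, according to the handles of $W$. We obtain a complex $Z^+$ with $\pi_1Z^+=G$. Its relative boundary matrix is that of $(W,X_J)$, which has determinant $\pm1$.

By Lemma 4.1, each $Z_i$ extends to a partial $p$-cover $Z_i^+$ of $Z^+$ with the same defect and with $H_2(Z_i^+,Z_i;\mathbb Q)=0$.

By Lemma 4.2, there are flat $L$-labellings $f_i^+$ of $Z_i^+$ whose restrictions to $Z_i$ are arbitrarily close to $f_i$. Taking products along lifts of based loops, each defines a cocycle for the fundamental group $\Phi^+\supset\Phi$ of the 1-skeleton of $Z^+$. Since $c$ is continuous, we can choose $f_i^+$ so that
$$\big|c_{f_i^+}(g_0,\dots,g_3)-c_{f_i}(g_0,\dots,g_3)\big|<1/i$$
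for all $g_0,\dots,g_3\in\Phi$ of length at most $i$.

Every relator of $Z^+$ is negligible for the sequence $(\Omega_i,f_i^+)$. So Lemma 2.1 gives a class $\beta^+\in H^3_b(G)$ with $\|\beta^+\|\le v_3$. The displayed estimate shows that $\beta^+|_H=\beta$. By (1) and (2),
$$v_3\|J\|=\beta^+|_H[X_J]\le v_3\|K\|.\qquad∎$$

Corollary B follows immediately.

*Proof of Corollary D.* By transitivity of $\le$ and Theorem A(1), the knots in question have nonincreasing volumes. By the Jørgensen–Thurston theorem [Th], volumes of hyperbolic 3-manifolds form a well-ordered set, and each volume is attained by finitely many manifolds. So only finitely many exteriors occur. Each exterior determines its knot up to mirror image [GL]. ∎
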